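\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\drar}{\dashrightarrow}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\step}[2]{\par\smallskip\noindent{\bf Step #1:} {\it #2}\par\noindent}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Boundedness in intermediate Kodaira dimension]{On the boundedness of minimal models of intermediate Kodaira dimension}
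\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that minimal klt $n$-fold pairs with $\kappa=n-1$, fixed Iitaka volume and a multisection of fixed degree are bounded, and not just bounded in codimension one. The analogous statement holds for $\kappa=n-2$ and for several classes of fibers of any dimension, and in general it follows from the cone and abundance conjectures for the fibers. For $\kappa\le n-4$, we show that boundedness in codimension one does not imply boundedness.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We work over $\cc$, and all boundaries have rational coefficients.

A projective klt pair $(X,\Delta)$ with $K_X+\Delta$ semi-ample comes with its Iitaka fibration $f\colon X\to Y$. The general fiber is a Calabi--Yau pair, and $K_X+\Delta\sim_\qq f^*N$ with $N$ ample. The number $N^{\dim Y}$ is the \emph{Iitaka volume}. A basic problem is to decide which conditions on the base and on the generic fiber confine $(X,\Delta)$ to finitely many algebraic families. For pairs of general type it is enough to fix the volume \cite{HMX18,MST20}, while in Kodaira dimension zero one has to bound the degree of a polarization \cite{Bir23}.

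Filipazzi studied $n$-folds with $\kappa=n-1$ and hyperstandard coefficients \cite[Theorem 1.1]{Fil24}. He proved that fixing the Iitaka volume and the degree of a multisection of $f$ gives boundedness in codimension one, that is, up to flops. Filipazzi, Hacon and Svaldi obtained boundedness for terminal threefolds without boundary, by an argument special to dimension three \cite{FHS}. Jiang, Jiao and M.~Zhu extended boundedness in codimension one to every Kodaira dimension and to DCC coefficients \cite{JJZ}. They also proved boundedness if the fibers have irregularity zero and $X$ carries an $f$-ample Weil divisor of bounded degree on the general fiber. Recently, H.~Zhu removed the assumption on the irregularity \cite{Zhu26}.

The last two results need a divisor of bounded degree that is ample on \emph{every} fiber. A multisection does not provide one, and these results only bound its relative ample model. Our first theorem bounds $X$ itself, in every dimension.

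\begin{theorem}\label{thm elliptic}
Fix positive integers $n$ and $d$, a real number $v>0$, and a DCC set $I\subset\qq\cap[0,1]$. The minimal projective klt pairs $(X,\Delta)$ of dimension $n$ with $\kappa(X,\Delta)=n-1$, Iitaka volume $v$ and coefficients in $I$, and whose Iitaka fibration has a multisection of degree $d$, form a bounded set.
\end{theorem}

To treat the other Kodaira dimensions, let $\mathfrak D(n,v,I,d)$ be the set of projective klt pairs $(X,\Delta)$ of dimension $n$ with coefficients in $I$ such that
\begin{itemize}
\item $K_X+\Delta$ is semi-ample, with Iitaka volume $v$; and
\item the \emph{generic} fiber of the Iitaka fibration, as a variety over $\cc(Y)$, has an ample $\qq$-Cartier integral Weil divisor of volume at most $d$.
\end{itemize}

\begin{theorem}\label{thm main}
The following subsets of $\mathfrak D(n,v,I,d)$ are bounded, together with their Iitaka fibrations:
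\begin{enumerate}
\item the pairs with $\kappa(X,\Delta)\ge n-2$;
\item the pairs, of any Kodaira dimension, whose general Iitaka fiber is an abelian variety, a hyperk\"ahler manifold with $b_2\ge6$, a rationally connected threefold, or a variety of Picard number one;
\item the pairs with $\kappa(X,\Delta)=n-r$, provided that the Morrison--Kawamata--Totaro cone conjecture and the abundance conjecture hold for projective klt pairs of dimension $r$.
\end{enumerate}
\end{theorem}

\begin{remark}
The numerical hypotheses are necessary. In a bounded set of Iitaka fibrations, the Iitaka volume takes finitely many values and the generic fibers have polarizations of bounded degree; see also \cite[\S~3]{Fil24}. Part (3) is conditional, and we do not know how to bound all of $\mathfrak D(n,v,I,d)$ without the cone conjecture.
\end{remark}

Both theorems follow from a statement about arbitrary Calabi--Yau fibrations. A \emph{vertical modification} of such a fibration is a crepant birational model with the same base and the same generic fiber. Admissible classes of Calabi--Yau pairs are defined in \S~\ref{sec cone}; they include the classes of fibers in Theorem~\ref{thm main}.

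\begin{theorem}\label{thm vertical}
Let $\mathfrak F$ be a bounded set of projective klt Calabi--Yau fibrations whose general fibers lie in an admissible class. Then the set of all vertical modifications of members of $\mathfrak F$ is bounded.
\end{theorem}

If the fibers have dimension at most two, every flop over the base is a vertical modification. Thus, for $\kappa\ge n-2$, flops preserve boundedness. One might expect the same whenever the cone conjecture holds. This is not so.

\begin{theorem}\label{thm example}
Let $0\le\kappa\le n-4$. There is a set of smooth good minimal $n$-folds of Kodaira dimension $\kappa$ that is bounded in codimension one, but not bounded. Its members have the same Iitaka volume, and their generic Iitaka fibers carry big divisors of a fixed volume.
\end{theorem}

In particular, ``ample'' cannot be replaced by ``big'' in the definition of $\mathfrak D(n,v,I,d)$, already for hyperk\"ahler fourfold fibers.

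We follow the general plan of \cite{FHS}. Given a family of fibrations $\mathcal X\to\mathcal Y\to T$, one shows that $\mathcal X\to\mathcal Y$ has finitely many models, and that every model of $\mathcal X_t\to\mathcal Y_t$ is a fiber of one of them. The first half goes back to Kawamata \cite{Kaw97} and was developed in \cite{FHS,LZ,Li23,MS24}. In \S~\ref{sec finite} we prove the version that we need along the same lines.

The difficulty lies in the second half. The relative Picard number can jump on a dense subset of $T$, as it does for the product of a curve with a varying K3 surface. In \cite{FHS,EFGMS,FX26} this is excluded by hypotheses such as $H^2(X,\OO_X)=0$, which fail in our setting. The jumps are caused by holomorphic $2$-forms that do not vanish on the general fiber. In \S~\ref{sec forms} we show that these forms are accounted for by a contraction $X\to V$ that \emph{remains a morphism on every vertical modification}. The reason is an integrality property of log discrepancies, in the spirit of the Reid--Tai criterion. We can then add to an ample class the pull-back of an ample class of $V$, so that the sum deforms in the family.

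\section{Preliminaries}

\subsection{Conventions}
Our terminology is that of \cite{KM98}. A \emph{cover} is a finite surjective morphism of normal varieties. We write $a_E(X,\Delta)$ for the log discrepancy of a divisor $E$ over $X$, and we put $a_v=c\,a_E$ if $v=c\ord_E$. With this normalization, log discrepancies do not change when we extend $v$ to a finite extension of $\cc(X)$ and take the crepant pull-back of $(X,\Delta)$ \cite[proof of Proposition 5.20]{KM98}.

Let $W$ be $\qq$-factorial and projective over $Y$. Let $\phi\colon W\drar X'$ be a birational contraction over $Y$, resolved by morphisms $p$ to $W$ and $q$ to $X'$. We call $\phi$ the \emph{ample model} of a $\qq$-divisor $D$ if
\begin{equation}\label{eq ample model}
p^*D\equiv_Y q^*H+E,
\end{equation}
where $H$ is ample over $Y$ and $E\ge0$ is $q$-exceptional. The ample model is unique: the negativity lemma determines $E$, and hence the curves contracted by $q$. If $H$ is ample on $X'$, then $\phi$ is the ample model of $\phi^*H:=p_*q^*H$.

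\subsection{Calabi--Yau fibrations}\label{sec cy}
A \emph{Calabi--Yau fibration} $f\colon(X,\Delta)\to Y$ is a contraction of normal quasi-projective varieties such that $(X,\Delta)$ is a klt pair and $K_X+\Delta\sim_{\qq,Y}0$. If $Y$ is a point, we speak of a \emph{Calabi--Yau pair}. We write $k=\cc(Y)$, and $X_k$ for the generic fiber. A \emph{vertical modification} of $f$ is a Calabi--Yau fibration $(X',\Delta')\to Y$ with a crepant birational map $X\drar X'$ over $Y$ that is an isomorphism on generic fibers.

A \emph{terminalization} $\mu\colon(W,\Delta_W)\to(X,\Delta)$ is a projective crepant birational morphism from a $\qq$-factorial terminal pair. It exists by \cite[Corollary 1.4.3]{BCHM}. The prime divisors of $W$ are exactly the divisors $E$ over $X$ with $a_E(X,\Delta)\le1$. So $W\drar X'$ is a birational contraction for every vertical modification $X'$.

We call $f$ \emph{vertically terminal} if every $\mu$-exceptional divisor dominates $Y$. In this case, $X\drar X'$ is itself a birational contraction. A $\mu$-exceptional divisor can be extracted by a projective morphism that is an isomorphism away from its center \cite[Corollary 1.39]{Kol13}. Extracting the vertical ones in turn, we obtain a vertical modification of $f$ that is vertically terminal.

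\subsection{Boundedness}
A \emph{family} $(\mathcal X,\mathcal B)\to\mathcal Y\to T$ is a Calabi--Yau fibration with $\mathcal X$ and $\mathcal Y$ flat and projective over a smooth variety $T$, such that $\Supp\mathcal B$ contains no fiber and every $(\mathcal X_t,\mathcal B_t)\to\mathcal Y_t$ is a Calabi--Yau fibration. By inversion of adjunction, this notion is stable under base change to smooth varieties. A set of projective Calabi--Yau fibrations is \emph{bounded} if its members are isomorphic to closed fibers of finitely many families. The underlying pairs are then bounded in the sense of \cite{Fil24}.

We will use that a very general closed fiber of a morphism of complex varieties is identified with the geometric generic fiber by an isomorphism of their base fields. This identification can be made compatible with any given finite set of algebraic data.

\subsection{The cone property}\label{sec cone}

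\begin{definition}
A Calabi--Yau pair $(F,\Delta_F)$ over a field has the \emph{cone property} if there is a cone $\Pi\subset N^1(F)_{\mathbb R}$, spanned by finitely many semi-ample divisors, whose translates under $\Aut(F,\Delta_F)$ cover the ample cone.

A class $\mathfrak K$ of complex Calabi--Yau pairs is \emph{admissible} if the following holds: whenever the fibers of a family of Calabi--Yau pairs over a Zariski dense set of points lie in $\mathfrak K$, the very general fiber has the cone property.
\end{definition}

\begin{lemma}\label{lemma admissible}
The Calabi--Yau pairs of dimension at most two form an admissible class. So do the Calabi--Yau pairs of each type listed in Theorem~\ref{thm main}(2) and, under the hypothesis of Theorem~\ref{thm main}(3), those of dimension $r$.
\end{lemma}

\begin{proof}
In each case, if a dense set of fibers is in the class, then so is the very general fiber. To see this, shrink the base until the family is topologically locally trivial and has a simultaneous resolution. So it suffices to check the cone property.

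The cone property passes from a small $\qq$-factorialization $\nu\colon F'\to F$ to $F$. Indeed, let $C$ be the pull-back of the ample cone of $F$. For each face of $\Pi$ having a translate whose relative interior meets $C$, fix one such translate. It is spanned by pull-backs of semi-ample divisors, and its relative interior lies in $C$. Every class in $C$ is moved into one of these relative interiors by an automorphism of the pair on $F'$, and such an automorphism descends to $F$.

For a $\qq$-factorial pair, the cone conjecture gives a rational polyhedral fundamental domain for the effective nef cone. By abundance, it is spanned by semi-ample divisors. The cone conjecture is known in dimension two \cite{Tot10}, for abelian varieties \cite{PS12}, and for rationally connected threefold pairs \cite[Theorem 1.3]{Xu26}; the required abundance is classical in these cases. For hyperk\"ahler manifolds with $b_2\ge6$, there is a fundamental domain spanned by finitely many nef divisors \cite{AV17,MY15}. These are semi-ample by the SYZ conjecture, proved in \cite{EM26,Ope26} and known earlier for all known deformation types. The case of Picard number one is trivial.
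\end{proof}

We need two facts on cones.

\begin{theorem}[{\cite[Theorem 3.8, Proposition 4.1, Corollary 4.15]{Loo14}}]\label{thm looijenga}
Let $C$ be an open convex cone containing no line, in a real vector space with a lattice. Let $\Lambda$ be a group of lattice automorphisms preserving $C$, and let $\Pi\subset\overline C$ be a rational polyhedral cone.
\begin{enumerate}
\item Only finitely many $\gamma\in\Lambda$ satisfy $\gamma\Pi\cap\Pi\cap C\neq\emptyset$.
\item If $\Lambda\Pi\supset C$, then $\Lambda$ is finitely generated.
\end{enumerate}
\end{theorem}

\subsection{Technical statements}\label{sec technical}
Let $V$ be a projective variety with rational singularities, and let $\tilde V\to V$ be a resolution. Then $H^2(V,\qq)\to H^2(\tilde V,\qq)$ is injective, with cokernel of type $(1,1)$; see \cite[\S~12.1]{KM92} and \cite[Chapter 12]{Kol95}. So $H^2(V,\qq)$ is a polarizable pure Hodge structure with $H^{0,2}=H^2(V,\OO_V)$. By the exponential sequence, its space of Hodge classes is $\NS(V)_\qq$. This applies to the total space and, by \cite{Amb05}, to the base of a projective Calabi--Yau fibration.

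The symbol $\mathcal U\to\mathcal M$ denotes the universal family over the fine moduli space of abelian varieties of some dimension, with a polarization of some degree and a level $3$ structure. It is quasi-projective and defined over $\qq$.

\begin{lemma}\label{lemma extend}
Let $(Z,\Delta_Z)$ be a klt pair. A rational map from $Z$ to a projective subvariety of $\mathcal U$ is a morphism.
\end{lemma}

\begin{proof}
The components of $\mathcal U$ are uniformized by the product of a vector space and a bounded domain, so they contain no rational curves. The fibers of a resolution of $Z$ are rationally chain connected \cite{HM07}, so they are contracted in $\mathcal U$.
\end{proof}

The next lemma is a variant of \cite[Lemma 4.6]{Dru18}.

\begin{lemma}\label{lemma product}
Let $Z$ be a normal projective variety with a dense open subset $S\times Q^\circ$, where $S$ is projective and $H^1(S,\OO_S)=0$. Assume that every prime divisor of $Z$ outside $S\times Q^\circ$ has the same valuation as $S\times P$, for a prime divisor $P$ on some normal birational model of $Q^\circ$. Then $Z=S\times Q$ for a compactification $Q$ of $Q^\circ$.
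\end{lemma}

\begin{proof}
Let $D$ be very ample on $Z$. As $H^1(S,\OO_S)=0$, we may assume that $D|_{S\times Q^\circ}=p_1^*D_S+p_2^*D_Q$. Let $s_i$ be a basis of $H^0(S,D_S)\subset\cc(S)$. The sections of $D$ over $S\times Q^\circ$ are the sums $\sum s_iu_i$ with $u_i\in H^0(Q^\circ,D_Q)$, and
\[
\ord_{S\times P}\Big(\sum s_iu_i\Big)=\min_i\ord_P(u_i).
\]
Hence $H^0(Z,D)=H^0(S,D_S)\otimes U$ for a subspace $U\subset H^0(Q^\circ,D_Q)$. So, on $S\times Q^\circ$, the embedding given by $D$ is a product of two embeddings followed by a Segre embedding. The claim follows by taking the closure of the image.
\end{proof}

\section{Examples}

\begin{example}\label{example hk}
For $j\ge1$, put
\[
m=5^j+1,\qquad e=m^2+m-1,\qquad x=2m+1,
\]
so that $x^2-4e=5$. Let $S$ be a K3 surface with $\Pic(S)=\zz L$ and $L^2=2e$, and let $M_j=S^{[2]}$. Then $\Pic(M_j)=\zz L\oplus\zz\delta$. For $H=aL-b\delta$, the Beauville--Bogomolov form is $q(H)=2(ea^2-b^2)$, and $H^4=3q(H)^2$.

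\emph{The manifolds $M_j$ are not bounded.} The smallest positive solution of $s^2-4et^2=5$ is $(x,1)$. So, by \cite[Lemma 13.3]{BM14}, $H$ is ample if and only if $0<b<2ea/x$. Let $H$ be ample, and put $u=ea^2-b^2$. Then
\[
u>ea^2\Big(1-\frac{4e}{x^2}\Big)=\frac{5e}{4e+5}\,a^2\ge a^2 .
\]
Also $2b<xa$, so $xa-2b\ge1$. Therefore
\[
4u=(xa-2b)(xa+2b)-5a^2>x-5u .
\]
Thus every ample divisor on $M_j$ has $H^4>12(x/9)^2$, and this tends to infinity with $j$.

\emph{The manifolds $M_j$ are bounded in codimension one.} We have $e\equiv1$ and $x\equiv-2$ modulo $5$. If the norm $b^2-ea^2$ of $b+a\sqrt e\in\zz[\sqrt e]$ is divisible by $5$, then $b\equiv\pm a$ modulo $5$. With the same sign,
\[
\tfrac15\,(b+a\sqrt e)(x\pm2\sqrt e)
\]
lies in $\zz[\sqrt e]$ and has norm $(b^2-ea^2)/5$. Starting from $m+\sqrt e$, whose norm is $-5^j$, we reach an element of norm $-1$. So there is a class in the positive cone of $M_j$ with $q=2$. Reflections in prime exceptional divisors move it into the closed movable cone \cite[\S~6]{Mar11}. It is then nef and big on a birational hyperk\"ahler model $M_j'$ \cite[Theorem 1.2]{BM14}, where its volume is $12$. Calabi--Yau varieties of fixed dimension with a nef and big divisor of bounded volume are bounded \cite[Corollary 1.6]{Bir23}. So the $M_j'$ are bounded, and $M_j\drar M_j'$ is an isomorphism in codimension one.
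\end{example}

\begin{proof}[Proof of Theorem \ref{thm example}]
Let $Z$ be a product of $\kappa$ curves of genus two and $n-4-\kappa$ elliptic curves. The manifolds $M_j\times Z$ are isomorphic in codimension one to the bounded manifolds $M_j'\times Z$. The assertions on the Iitaka fibrations are clear from Example~\ref{example hk}. An ample divisor $H$ on $M_j\times Z$ is, up to linear equivalence, a sum of pull-backs of ample divisors on the two factors. Hence $H^n\ge(H|_{M_j})^4$, and the set is not bounded.
\end{proof}

\section{Finiteness of models}\label{sec finite}

In this section, $f\colon(X,\Delta)\to Y$ is a Calabi--Yau fibration whose geometric generic fiber has the cone property, and $\mu\colon W\to X$ is a terminalization.

By a theorem of J.~Xu \cite{Xu20}, the group $\mathsf A=\Aut^0(X_k,\Delta_k)$ is an abelian variety of dimension $h^1(\OO_{X_k})$. It has finite index in the group of automorphisms that act trivially on $N^1$ \cite[Theorem 2.10]{Bri18}. By the Lang--N\'eron theorem, for each finite extension $k'/k$ the group $\mathsf A(k')$ has a divisible subgroup with finitely generated quotient.

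We start with a descent statement; compare \cite{BLvL} for K3 surfaces.

\begin{lemma}\label{lemma descent}
The pair $(X_k,\Delta_k)$ has the cone property over $k$.
\end{lemma}

\begin{proof}
Let $\Pi$ be a cone as in the definition for $X_{\bar k}$, spanned by semi-ample divisors $L_i$. By Theorem~\ref{thm looijenga}(2), the image of $\Aut(X_{\bar k},\Delta_{\bar k})$ in $\mathrm{GL}(N^1(X_{\bar k}))$ is finitely generated. Choose a finite Galois extension $k'/k$, with group $G$, over which the $L_i$ and lifts of the generators are defined. The group $\Theta=\Aut(X_{k'},\Delta_{k'})\rtimes G$ acts on $N^1(X_{\bar k})$. The kernel of this action contains the normal subgroup $\mathsf A(k')$ with finite index.

Let $\alpha$ be an ample class on $X_k$, and choose $g\in\Aut(X_{k'},\Delta_{k'})$ with $g\alpha\in\Pi$. The homomorphism
\[
s_g\colon G\to\Theta,\qquad \tau\mapsto g\tau g^{-1},
\]
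takes values in the stabilizer of $g\alpha$. By Theorem~\ref{thm looijenga}(1), as $\alpha$ varies there are finitely many possibilities for $s_g$ modulo $\mathsf A(k')$. The homomorphisms with a given reduction are classified, up to conjugation by $\mathsf A(k')$, by $H^1(G,\mathsf A(k'))$ for the corresponding action of $G$. This group is finite, because it is killed by $|G|$ and multiplication by $|G|$ on $\mathsf A(k')$ has finite kernel and cokernel.

So there are $g_1,\dots,g_p$ such that every $s_g$ equals $us_{g_j}u^{-1}$ for some $j$ and some $u\in\mathsf A(k')$. Then $\gamma=g_j^{-1}u^{-1}g$ commutes with $G$, so it is defined over $k$. The class $\gamma\alpha$ is $G$-invariant and lies in $g_j^{-1}\Pi$. Hence it lies in the cone spanned by the norms of the divisors $g_j^{-1}L_i$, which are semi-ample on $X_k$.
\end{proof}

\begin{proposition}\label{prop finite}
There are a finitely generated group $\Gamma$ of pseudo-automorphisms of $(W,\Delta_W)$ over $Y$, and finitely many birational contractions $\phi_i\colon W\drar X_i$ over $Y$, with the following property. If $D$ is a $\qq$-divisor on $W$ and $D|_{W_k}$ is the pull-back of an ample $\qq$-divisor on $X_k$, then some $\phi_i$ is the ample model of $\gamma^*D$ for some $\gamma\in\Gamma$.
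\end{proposition}

\begin{proof}
\step{1}{We define $\Gamma$.}
Let $g\in\Aut(X_k,\Delta_k)$, and let $\Omega$ be a generator of $H^0(X_k,m(K_{X_k}+\Delta_k))$, with $m$ sufficiently divisible. Then $g^*\Omega=\chi\Omega$ with $\chi\in k^*$. For general $y\in Y$, the integral of $|\Omega|^{2/m}$ over $X_y$ is finite and $g$-invariant. So $|\chi(y)|=1$, and $\chi$ is constant. Since $K_X+\Delta\sim_{\qq,Y}0$, it follows that $g$ preserves the log discrepancies of all divisors over $X$. Thus $g$ is a pseudo-automorphism of $(W,\Delta_W)$ over $Y$.

The resulting action on $N^1(W/Y)$ preserves the lattice of classes of Weil divisors. As $\mathrm{GL}_\rho(\zz)$ is residually finite, the divisible subgroup of $\mathsf A(k)$ acts trivially. Let $x_1,\dots,x_r$ generate $\mathsf A(k)$ modulo this subgroup. By Lemma~\ref{lemma descent} and Theorem~\ref{thm looijenga}(2), the image of $\Aut(X_k,\Delta_k)$ in $\mathrm{GL}(N^1(X_k))$ is finitely generated. Let $\Gamma$ be generated by lifts of its generators and by the $x_j$.

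\step{2}{We move $D$ into a fixed polyhedral cone.}
Let $L_i$ be the semi-ample divisors on $X_k$ given by Lemma~\ref{lemma descent}, and write $D|_{W_k}=\mu^*D_k$. After applying an element of $\Gamma$, we have $D_k\equiv L=\sum a_iL_i$ with $a_i\in\qq_{\ge0}$. Write $t_x$ for the automorphism given by $x\in\mathsf A$, and put $\varphi_L(x)=t_x^*L-L$.

Up to a multiple, $\varphi_L$ is a homomorphism $\mathsf A\to\Pic^0_{X_k/k}$ of abelian varieties of the same dimension. Its kernel preserves an ample line bundle, so it is affine and hence finite. Therefore $D_k\sim_\qq L+\varphi_L(x)$ for some $x\in\mathsf A(k)\otimes\qq$. Write $x=u+\sum c_jx_j$ with $u\in\mathsf A(k)$ and $c_j\in[0,1]\cap\qq$. As $\mathsf A$ acts trivially on $\Pic^0$,
\[
t_{-u}^*D_k\sim_\qq L+\varphi_L\Big(\sum c_jx_j\Big).
\]
The right-hand side is a convex combination of the divisors $t_z^*L=\sum a_it_z^*L_i$, where $z$ runs over the sums of subsets of $\{x_1,\dots,x_r\}$.

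Let $D_1,\dots,D_s$ be Cartier divisors on $W$ consisting of extensions of multiples of the $\mu^*t_z^*L_i$, and of finitely many vertical divisors whose non-negative combinations give all vertical classes in $N^1(W/Y)$. We may assume that they are all free over a dense open subset of $Y$. We have shown that, for some $\gamma\in\Gamma$, the divisor $\gamma^*D$ is numerically equivalent over $Y$ to a non-negative rational combination of the $D_j$.

\step{3}{We show that this cone gives finitely many ample models.}
Consider the $\mathbb N^s$-graded $\OO_Y$-algebra $R=\bigoplus_{m}(f\mu)_*\OO_W(\sum m_jD_j)$. As in \cite[Corollary 1.1.9]{BCHM}, let $p\colon P=\mathbb P(\bigoplus\OO_W(D_j))\to W$, with tautological divisor $\xi$, and let $\Sigma$ be the sum of the coordinate hyperplanes. The pair $(P,\Sigma+p^*\Delta_W)$ is dlt, its log canonical divisor is $\qq$-linearly trivial over $Y$, and all strata of $\Sigma$ dominate $Y$.

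Since $\xi$ is free over a dense open subset of $Y$, there is $0\le\Xi\sim_Y\xi$ containing no stratum. For $0<\epsilon\ll1$, the pair $(P,\Sigma+p^*\Delta_W+\epsilon\Xi)$ is dlt, and it is a good minimal model over an open subset of $Y$ whose preimage meets every stratum. By \cite[Theorem 1.1]{HX13}, it has a good minimal model over $Y$. So $R$ is finitely generated.

If $\sum m_jD_j$ is big over $Y$, then by \cite{BCHM} it has an ample model, namely $\mathrm{Proj}_Y\bigoplus_lR_{lm}$. This is the quotient of $\mathrm{Spec}_YR$ by $\mathbb G_m^s$ for the character $m$. The semistable locus depends only on which subsets of the degrees of the generators of $R$ span a cone containing $m$. So only finitely many ample models occur.
\end{proof}

\section{Holomorphic two-forms on Calabi--Yau fibrations}\label{sec forms}

In this section, $f\colon(X,\Delta)\to Y$ is any projective Calabi--Yau fibration.

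\begin{definition}\label{def special}
Let $\tilde X\to X$ be a Galois cover with group $G$. A morphism $\alpha\colon\tilde X\to V_1$ to a projective variety is
\begin{itemize}
\item of \emph{abelian type} if there is a finite morphism $V_1\to\mathcal U$ such that $\tilde X\to\mathcal U$ factors through an intermediate cover $\hat X$ that is quasi-\'etale over $X$;
\item of \emph{product type} if $H^1(V_1,\OO_{V_1})=0$ and $\alpha$ is induced by the first projection of an intermediate cover $V_1\times Q$ whose map to $Y$ factors through $Q$.
\end{itemize}
Given finitely many morphisms $\alpha_i\colon\tilde X\to V_i$ of these types, $f$ and the $\alpha_i\circ g$ induce a morphism
\begin{equation}\label{eq special}
X\to Y\times\Big(\prod_{g\in G}\prod_iV_i\Big)\Big/G .
\end{equation}
A contraction $h\colon X\to V$ is \emph{special} if it is the Stein factorization of such a morphism.
\end{definition}

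\begin{lemma}\label{lemma regular}
Assume that $f$ is vertically terminal and that $h\colon X\to V$ is special. Then $X'\drar V$ is a morphism for every vertical modification $X'$.
\end{lemma}

\begin{proof}
It suffices to show that each $\alpha_i$ is regular on the normalization of $X'$ in $\cc(\tilde X)$. Recall that every prime divisor of $X'$ is a prime divisor of $X$.

If $\alpha_i$ is of abelian type, the normalization of $X'$ in $\cc(\hat X)$ is quasi-\'etale over $X'$. So it underlies a klt pair, and its map to $\mathcal U$ is regular by Lemma~\ref{lemma extend}. This suffices, as $V_i\to\mathcal U$ is finite.

If $\alpha_i$ is of product type, let $Z$ be the normalization of $X'$ in $\cc(V_i\times Q)$. Over a dense open subset of $Y$ it equals $V_i\times Q^\circ$. Its remaining prime divisors are divisors of $V_i\times Q$ contained in $V_i\times(Q\setminus Q^\circ)$. So Lemma~\ref{lemma product} applies.
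\end{proof}

\begin{proposition}\label{prop forms}
Let $\sigma\in H^{2,0}(X)$. There are a Galois cover $\tilde X\to X$, morphisms $\alpha\colon\tilde X\to V_1$ of abelian type and $\beta\colon\tilde X\to S_0$ of product type, and classes $\xi_1\in H^2(V_1,\cc)$ and $\xi_0\in H^2(S_0,\cc)$, such that $\sigma-\alpha^*\xi_1-\beta^*\xi_0$ vanishes on the general fiber over $Y$ of a resolution of $\tilde X$.
\end{proposition}

\begin{proof}
We regard $\sigma$ as a closed holomorphic $2$-form on every smooth projective variety that dominates $X$.

\step{1}{We split the geometric generic fiber.}
The irregularity of a Calabi--Yau pair is at most its dimension \cite{Amb05}. Take a quasi-\'etale cover of $X_{\bar k}$ of maximal irregularity. By \cite[Corollary 1.3]{MW} and \cite[Theorem 1.5]{HP19}, a further quasi-\'etale cover is a product of an abelian variety $A$, irreducible symplectic varieties, strict Calabi--Yau varieties of dimension at least three, and a rationally connected variety, from which the boundary is pulled back.

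Let $S$ be the product of the symplectic factors on which $\sigma$ is not zero, and let $R$ be the product of the remaining factors other than $A$. On $A\times S\times R$, the form $\sigma$ restricts to $\sigma_A+\sigma_S$, with $\sigma_S$ symplectic on $S_{\rm reg}$. By maximality, no quasi-\'etale cover of $S$ or $R$ has a non-zero reflexive $1$-form.

Choose a finite Galois extension $k'/k$ over which all this is defined, and a geometrically integral quasi-\'etale cover $F\to A\times S\times R$ over $k'$ such that $k'(F)$ is Galois over $\cc(X)$. Let $G$ be the Galois group and $\tilde X\to X$ the corresponding cover. We will enlarge $k'$ finitely many times, changing $G$ and $\tilde X$ accordingly. After replacing $A$ by an \'etale cover, we may assume that $F\to A$ has connected fibers.

The tangent sheaf of $F$ splits as $\mathcal T_A\oplus\mathcal T_S\oplus\mathcal T_R$. Over $\bar k$, the variety $F$ is dominated by a product of quasi-\'etale covers of the three factors. By the K\"unneth formula, every reflexive $1$-form on $F$ comes from $A$, and $\mathrm{Hom}(\mathcal T_S,\mathcal T_A\oplus\mathcal T_R)=0$. Therefore:
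\begin{itemize}
\item $F\to A$ is the Albanese map;
\item $\sigma_A$ is the only element of $\bigwedge^2H^0(F,\Omega_F^{[1]})$ such that $\sigma|_F-\sigma_A$ is killed by contraction with every global vector field; and
\item $\mathcal T_S$ is the only complement of $\ker\sigma_S=\mathcal T_A\oplus\mathcal T_R$.
\end{itemize}
So the semilinear action of $G$ on $F$ descends to $A$, and it preserves $\sigma_A$ and $\mathcal T_S$.

\step{2}{We show that $S$ is constant.}
Spread $S$ out to a projective family $\mathcal S\to Y'^\circ$ with normal fibers, where $Y'^\circ$ is a smooth model of $k'$. Restrict $\sigma$ to $\{a\}\times\mathcal S\times\{r\}$, where $a\in A(k')$ and $r\in R_{\rm reg}(k')$. After shrinking $Y'^\circ$, we get a $2$-form on the smooth locus of $\mathcal S\to Y'^\circ$ that is non-degenerate along the fibers. So each local vector field on $Y'^\circ$ has a unique lift orthogonal to the fibers, which extends to $\mathcal S$ by normality.

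The flows of these lifts identify nearby fibers. They preserve the first Chern class of a polarization, and hence the polarization, since $H^1(\OO_S)=0$. The scheme of polarized isomorphisms with a fixed fiber $S_0$ is of finite type, and it dominates $Y'^\circ$. After enlarging $k'$, we have $S=S_0\times_\cc k'$.

\step{3}{We construct $\beta$.}
Let $Q$ be a smooth projective complex model of $k'(A\times R)$ with a morphism to $Y$. Let $Z$ be the normalization of $X$ in $\cc(S_0\times Q)$. Over a dense open subset of $Y$, it is a product $S_0\times Q^\circ$. We check the hypothesis of Lemma~\ref{lemma product}.

Let $E_Z\subset Z$ be a vertical prime divisor, lying over $E\subset X$. Let $v$ be the multiple of $\ord_{E_Z}$ that extends $\ord_E$. Since $E$ is vertical, $v$ is non-trivial on $\cc(Q)$. After blowing up $Q$, its restriction is $c\ord_P$ for a prime divisor $P\subset Q$ and some $c>0$. The crepant pull-back of $(X,\Delta)$ to $S_0\times Q$ is sub-klt, and its boundary is pulled back from $Q$. So, over the generic point of $P$, this boundary is $b\,(S_0\times P)$ with $b<1$. Hence
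\begin{equation}\label{eq discrepancy}
1\ge a_E(X,\Delta)=\lambda+(1-b)c>\lambda,\qquad\text{where }\lambda=a_v(S_0\times Q,S_0\times P).
\end{equation}
The pair $(S_0\times Q,S_0\times P)$ is plt over the generic point of $P$. So $\lambda\ge0$, with equality only if $E_Z$ and $S_0\times P$ have the same valuation. By \eqref{eq discrepancy}, it is enough to show that $\lambda$ is an integer.

The algebraic closure of $\cc(Q)$ in $\cc(\tilde X)$ consists of the functions killed by $\mathcal T_S$, so it is $G$-stable. Its field of invariants $L_0\subset\cc(X)$ has transcendence degree $l=\dim Q$. Also $L_0\subset\cc(Q)$, because $\cc(Q)$ is algebraically closed in $\cc(S_0\times Q)$. Choose a uniformizer $u_1$ for $v|_{L_0}$, and units $u_2,\dots,u_l\in L_0$ whose residues form a transcendence basis of the residue field. Then $\theta=d\log u_1\wedge\dots\wedge d\log u_l$ generates $\omega_Q(P)$ at the generic point of $P$.

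By the K\"unneth formula, $\sigma=\sigma_0+\sigma_Q$ on $S_0\times Q$, with $\sigma_0$ symplectic on $S_0$. Put $2\nu=\dim S_0$. The form
\[
\Omega=\sigma^{\nu}\wedge\theta=\sigma_0^{\nu}\wedge\theta
\]
generates $\omega_{S_0\times Q}(S_0\times P)$ over the generic point of $P$. But $\Omega$ is a rational top form on $X$. Therefore $\lambda=1+\ord_E\Omega\in\zz$.

By Lemma~\ref{lemma product}, $Z$ is a product with factor $S_0$. So $\beta\colon\tilde X\to Z\to S_0$ is of product type. Let $\xi_0\in H^{2,0}(S_0)$ be the class of $\sigma_0$.

\step{4}{We show that $\sigma_A$ comes from an abelian scheme over a projective base.}
Let $A^0$ be a copy of $A$ on which $G$ acts through the linear parts of its action on $A$. The \'etale map $A\to A^0$ given by $a\mapsto\sum_{g\in G}(a-g(0))$ is equivariant, and $\sigma_A$ descends to $A^0$. The first cohomology of $A^0$ gives a $G$-equivariant polarizable integral variation of Hodge structures on a suitable $Y'^\circ$. Its pull-back to an open subset of $\tilde X$ descends to a dense smooth open subset $X^\circ\subset X$. Let $\mathbb H$ be the resulting rational variation on $X^\circ$.

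As $\sigma$ is closed, $\sigma_A$ is a flat section of $\bigwedge^2\mathbb H_\cc$. Let $\mathbb U\subset\mathbb H_\cc$ be the image of $\sigma_A\colon\mathbb H_\cc^\vee\to\mathbb H_\cc$. It is a local subsystem, and $\sigma_A$ is a non-degenerate element of $\bigwedge^2\mathbb U$. Since $\mathbb U$ is of type $(1,0)$, it is unitary.

Let $\pi_0\subset\pi_1(X^\circ)$ be the kernel of the monodromy of $\mathbb U$, and put $\mathbb H_1=\mathbb H^{\pi_0}$. Then $\mathbb U\subset\mathbb H_{1,\cc}$, and
\begin{equation}\label{eq faithful}
\text{a loop that acts trivially on $\mathbb U$ acts trivially on $\mathbb H_1$.}
\end{equation}
The local system $\mathbb H$ is semisimple, and its isotypic components are subvariations of Hodge structures \cite[\S~4.2]{Del71}, \cite[Proposition 1.13]{Del87}. As $\pi_0$ is normal, $\mathbb H_1$ is a sum of isotypic components. Since $F$ is geometrically integral over $k'$, the pull-back of $\mathbb H_1$ to $\tilde X$ comes from $Y'^\circ$. So $\mathbb H_1$ is the first cohomology of a $G$-equivariant quotient $A^0\to J$, and $\sigma_A$ is pulled back from $J$.

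Fix a $G$-invariant polarization on $J$, and enlarge $k'$ so that the $3$-torsion of $J$ is rational. Let $Y'$ be a smooth projective $G$-equivariant model of $k'$ over $Y$, in which the complement of $Y'^\circ$ is a normal crossing divisor. The local monodromies along this divisor are quasi-unipotent. So they have finite order on the unitary system $\mathbb U$, and hence on $\mathbb H_1$ by \eqref{eq faithful}. Being trivial modulo $3$, they are trivial. Therefore the classifying map extends to $Y'\to\mathcal M$, and $J$ extends to a $G$-equivariant abelian scheme $\mathcal J\to Y'$. The local system $\mathbb U$ and the flat section $\sigma_A$ extend to $Y'$.

Let $G_0\subset G$ be the subgroup that fixes the $3$-torsion sections, and put $\hat X=\tilde X/G_0$. The map $\tilde X\drar\mathcal J\to\mathcal U$ is $G_0$-invariant, so it factors through $\hat X$.

\step{5}{We show that $\hat X\to X$ is quasi-\'etale.}
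Horizontal divisors do not ramify in $\tilde X$. Let $\tilde E\subset\tilde X$ be a vertical prime divisor, lying over $E\subset X$. Let $g$ generate its inertia group, of order $e$, and put $v=\frac1e\ord_{\tilde E}$. We have to show that $g\in G_0$.

Let $x\in\mathcal J$ be the image of a general point of $\tilde E$, lying over $y\in Y'$. Then $g$ fixes $x$, and it acts on
\[
\mathbb U_y\subset H^0(\mathcal J_y,\Omega^1)=T_x^*\mathcal J_y .
\]
Lift an eigenbasis of $\mathbb U_y$ to functions $z_1,\dots,z_s\in\mathfrak m_{\mathcal J,x}$ with $g^*z_i=\chi_iz_i$. If $g$ acts on the conormal direction of $\tilde E$ by the primitive $e$-th root of unity $\zeta$, then $\chi_i=\zeta^{e\,v(z_i)}$. As $g$ preserves the non-degenerate element $\sigma_A\in\bigwedge^2\mathbb U_y$, we have $\prod\chi_i=1$. So $\sum v(z_i)$ is a non-negative integer.

By Poincar\'e reducibility, we may assume that there is an \'etale cover $J\times J'\to A$ whose composite with $A\to J$ is a positive multiple $[m]$ of the first projection. Let $Q'\to Y'$ be a smooth projective model of $k'(J'\times S\times R)$, and put $Z'=\mathcal J\times_{Y'}Q'$. Extend $v$ to an algebraic closure of $\cc(X)$, and restrict it to $\cc(Z')$. As in Step 3, we may assume that $v$ restricts to $c\ord_P$ on $Q'$, with $c>0$. Over the generic point of $P$, the crepant boundary on $Z'$ is $bZ'_P$ with $b<1$, where $Z'_P$ is the preimage of $P$.

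Near $x$, the divisors $\{z_i=0\}$ have simple normal crossings relative to $Y'$. Since $[m]$ is \'etale, their pull-backs to $Z'$ together with $Z'_P$ have normal crossings near the center of $v$. Hence
\[
\sum v(z_i)\le a_v(Z',Z'_P)=a_E(X,\Delta)-(1-b)c<1 .
\]
So every $v(z_i)$ is zero, and $g$ acts trivially on $\mathbb U_y$. The action of $g$ on $H^1(\mathcal J_y,\qq)$ is the monodromy of $\mathbb H_1$ along a small loop around $E$. By \eqref{eq faithful}, it is trivial. So $g$ is the identity on $\mathcal J_y$, and it fixes every $3$-torsion section.

\step{6}{We construct $\alpha$.}
Let $Y'\to M\to\mathcal M$ be the Stein factorization, and put $V_1=\mathcal U\times_{\mathcal M}M$. This variety is projective and finite over $\mathcal U$. By Step 5 and Lemma~\ref{lemma extend}, the map $\hat X\drar\mathcal U$ is regular. So $\alpha\colon\tilde X\to V_1$ is a morphism of abelian type.

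Since $Y'\to M$ has connected fibers, the flat section $\sigma_A$ descends to $M$. The Leray spectral sequence of the abelian scheme $V_1\to M$ degenerates, so this section comes from a class $\xi_1\in H^2(V_1,\cc)$. On a general fiber, $\alpha^*\xi_1+\beta^*\xi_0$ is the class of $\sigma_A+\sigma_S$, as required.
\end{proof}

For a projective morphism $W\to Y$, let $Z(W/Y)\subset H^2(W,\qq)$ be the space of classes that vanish on every closed fiber.

\begin{corollary}\label{cor decomposition}
Let $\mu\colon W\to X$ be a terminalization. There is a special contraction $h\colon X\to V$ such that
\[
H^2(W,\qq)=\NS(W)_\qq+\mu^*h^*H^2(V,\qq)+Z(W/Y).
\]
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop forms} to a basis of $H^{2,0}(X)=H^{2,0}(W)$, and pass to a common Galois cover. Let $h$ be the resulting special contraction. Let $I\subset H^2(W,\qq)$ be the Hodge substructure of classes that vanish on the general fiber $W_y$.

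For $\sigma$ in the basis, the average over $G$ of $\alpha^*\xi_1+\beta^*\xi_0$ is pulled back from the target of \eqref{eq special}, and hence from a class $\xi\in H^2(V,\cc)$. As $W_y$ has rational singularities, $H^2(W_y,\cc)$ injects into the cohomology of any smooth projective variety that surjects onto $W_y$. So $\sigma-\mu^*h^*\xi\in I_\cc$. Thus $H^2(W,\qq)/(I+\mu^*h^*H^2(V,\qq))$ is of type $(1,1)$.

The sheaf $R^2(f\mu)_*\OO_W$ is torsion-free by Koll\'ar's theorem \cite[Chapter 10]{Kol95}, because $(W,\Delta_W)$ is klt and $K_W+\Delta_W\sim_{\qq,Y}0$. So $I^{0,2}\subset H^2(W,\OO_W)$ maps to zero in this sheaf, and hence in $H^2(W_y,\OO_{W_y})$ for \emph{every} $y\in Y$. The projection of $H^2(W_y,\cc)$ onto $\mathrm{Gr}_F^0$ factors through $H^2(W_y,\OO_{W_y})$. So the image of $I$ in $H^2(W_y,\qq)$ is of type $(1,1)$ for every $y$. Hence $I/Z(W/Y)$ is of type $(1,1)$.

Therefore the quotient of $H^2(W,\qq)$ by $\mu^*h^*H^2(V,\qq)+Z(W/Y)$ is of type $(1,1)$. By semisimplicity, it is spanned by the images of Hodge classes.
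\end{proof}

\section{Boundedness of Iitaka fibrations}

\begin{proof}[Proof of Theorem \ref{thm vertical}]
\step{1}{We prepare the family.}
We may assume that the members of $\mathfrak F$ are fibers of one family $(\mathcal X,\mathcal B)\to\mathcal Y\to T$. By Noetherian induction, we may assume that they lie over a dense subset of $T$, and we may replace $T$ by any variety that is \'etale over it. We do so without further mention. By admissibility, the geometric generic fiber of $(\mathcal X,\mathcal B)\to\mathcal Y$ has the cone property.

Extract the vertical divisors of log discrepancy at most one, as in \S~\ref{sec cy}. For general $t$, this replaces $\mathcal X_t$ by a vertical modification, so it does not change the set of vertical modifications. Next, spread out a terminalization of the geometric generic fiber of $\mathcal X\to T$. By \cite[\S~12.1]{KM92}, see \cite[Proposition 2.9]{Xu26}, we obtain a terminalization $\mu\colon\mathcal W\to\mathcal X$ that restricts to a terminalization of every fiber. The total space remains $\qq$-factorial after base change and shrinking, since a small $\qq$-factorialization is an isomorphism on general fibers. Every $\mu$-exceptional divisor dominates $\mathcal Y$, so we may assume that every $(\mathcal X_t,\mathcal B_t)\to\mathcal Y_t$ is vertically terminal.

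\step{2}{We choose special contractions in the family.}
The field $\overline{\cc(T)}$ is isomorphic to $\cc$. So Corollary~\ref{cor decomposition} applies to the geometric generic fiber over $T$. Spread out the covers and morphisms of Definition~\ref{def special}. We obtain $h\colon\mathcal X\to\mathcal V$, with $\mathcal V$ projective over $T$, such that $h_t$ is special for every $t$. Spread out also a set of generators of the N\'eron--Severi group to Cartier divisors $\mathcal N_j$ on $\mathcal W$. Consider the equality
\begin{equation}\label{eq family}
H^2(\mathcal W_t,\qq)=\sum_j\qq\,c_1(\mathcal N_j|_{\mathcal W_t})+\mu_t^*h_t^*H^2(\mathcal V_t,\qq)+Z(\mathcal W_t/\mathcal Y_t).
\end{equation}
It can be checked with $\qq_\ell$-coefficients, so it depends only on the underlying schemes. Hence it holds for very general $t$.

Now $Z(\mathcal W_t/\mathcal Y_t)$ is the kernel of $H^2(\mathcal W_t,\qq)\to H^0(\mathcal Y_t,R^2\qq)$, where $R^2\qq$ is the higher direct image under $\mathcal W_t\to\mathcal Y_t$. By proper base change, all terms of \eqref{eq family} are stalks of constructible subsheaves of one constructible sheaf on $T$. So we may assume that \eqref{eq family} holds for every $t$.

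\step{3}{We specialize the models of the total space.}
Apply Proposition~\ref{prop finite} to $(\mathcal X,\mathcal B)\to\mathcal Y$. We get a finitely generated group $\Gamma$ and finitely many maps $\phi_i\colon\mathcal W\drar\mathcal X_i$. Let $\mathcal B_i$ be the push-forward of the boundary of $\mathcal W$.

Shrink $T$ so that each of the finitely many generators of $\Gamma$ is an isomorphism between open subsets of $\mathcal W$ whose complements have codimension at least two in every fiber. This property is stable under products and inverses. So \emph{every} $\gamma\in\Gamma$ induces a pseudo-automorphism $\gamma_t$ of \emph{every} fiber. It preserves the boundary, and it is compatible with the restriction of $\qq$-line bundles.

Shrink $T$ further so that each $(\mathcal X_i,\mathcal B_i)\to\mathcal Y\to T$ is a family and each $\phi_{i,t}$ is a birational contraction. We may also assume that a fixed resolution of $\phi_i$ restricts to a resolution of each $\phi_{i,t}$, with exceptional divisors restricting to exceptional divisors. Then \eqref{eq ample model} restricts to the fibers. So, whenever $\phi_i\circ\gamma$ is the ample model of $\mathcal D$, the map $\phi_{i,t}\circ\gamma_t$ is the ample model of $\mathcal D|_{\mathcal W_t}$ for every $t$.

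\step{4}{We find an ample class that deforms.}
Let $t\in T$, and let $(X',\Delta')\to\mathcal Y_t$ be a vertical modification of the fiber over $t$. Let $\psi\colon\mathcal W_t\drar X'$ be the induced birational contraction, and let $D'$ be ample on $X'$. By \eqref{eq family},
\[
c_1(\psi^*D')=c_1(\mathcal N|_{\mathcal W_t})+\mu_t^*h_t^*\xi+z,
\]
where $\mathcal N$ is a rational combination of the $\mathcal N_j$ and $z\in Z(\mathcal W_t/\mathcal Y_t)$. By the semisimplicity of polarizable Hodge structures, we may take $\xi$ and $z$ to be Hodge classes. As $h_t$ is a Calabi--Yau fibration, \S~\ref{sec technical} gives $\xi=c_1(M)$ for a $\qq$-Cartier divisor $M$ on $\mathcal V_t$. The class $z$ has degree zero on all curves contracted over $\mathcal Y_t$.

By Lemma~\ref{lemma regular}, the map $h'\colon X'\to\mathcal V_t$ is a morphism. Let $\mathcal H$ be ample on $\mathcal V$, and choose $m$ such that $m\mathcal H_t-M$ is ample. Then
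\[
D''=D'+h'^*(m\mathcal H_t-M)
\]
is ample on $X'$, and
\[
\psi^*D''\equiv_{\mathcal Y_t}\mathcal D|_{\mathcal W_t},\qquad\text{where }\mathcal D=\mathcal N+m\,\mu^*h^*\mathcal H .
\]
So $\psi$ is the ample model of $\mathcal D|_{\mathcal W_t}$.

\step{5}{We identify $X'$ with a fiber of some $\mathcal X_i$.}
Let $y\in\mathcal Y_t$ be general. Then $X'_y=\mathcal X_y$, so $\mathcal D|_{\mathcal W_y}$ is numerically the pull-back of an ample divisor on $\mathcal X_y$. Let $\mathcal A$ be ample on $\mathcal X$. For small $\delta>0$, both $\mathcal D-\delta\mu^*\mathcal A$ and $\mu^*\mathcal A-\delta\mathcal D$ are nef on $\mathcal W_y$. So they are nef on the generic fiber of $\mathcal W\to\mathcal Y$. On that fiber, $\mathcal D$ is therefore $\mu$-numerically trivial. By the basepoint-free theorem, it is the pull-back of a $\qq$-divisor on the generic fiber of $\mathcal X\to\mathcal Y$, and this divisor is ample.

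By Proposition~\ref{prop finite}, some $\phi_i\circ\gamma$ is the ample model of $\mathcal D$. By Step 3 and the uniqueness of ample models, $\psi$ agrees with $\phi_{i,t}\circ\gamma_t$ up to an isomorphism $X'\cong\mathcal X_{i,t}$ over $\mathcal Y_t$. Both boundaries are push-forwards of the boundary of $\mathcal W_t$. So $(X',\Delta')\to\mathcal Y_t$ is a fiber of one of the families $(\mathcal X_i,\mathcal B_i)\to\mathcal Y\to T$.
\end{proof}

It remains to produce one bounded model with the given generic fiber. For this, we use the polarized case.

\begin{theorem}[\cite{JJZ,Zhu26}]\label{thm polarized}
Consider the pairs in $\mathfrak D(n,v,I,d)$ that carry a $\qq$-Cartier integral Weil divisor which is ample over the base of the Iitaka fibration and has volume at most $d$ on the general fiber. Their Iitaka fibrations form a bounded set.
\end{theorem}

\begin{proof}
The proof of \cite[Corollary 1.8]{JJZ}, which relies on \cite{Bir21}, gives $\epsilon>0$, $r>0$ and a finite set $\Phi\subset\qq$ with the following properties. Each pair is $\epsilon$-log canonical with coefficients in $\Phi$. Moreover, if $K_X+\Delta\sim_\qq f^*N$, there is a very ample divisor $H$ on $Y$ such that $H^{\dim Y}\le r$ and $H-N$ is ample. Under these conditions, the couples $(X,\Supp(\Delta+f^*H))$ are bounded by \cite[Theorem 1.3]{Zhu26}. By \cite[Lemma 2.10]{Zhu26}, the fibrations are then fibers of finitely many families.
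\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Let $(X,\Delta)$ belong to one of the subsets in the statement, and let $A$ be the given ample divisor on the generic fiber $X_k$. Take the closure $\bar A$ of its pull-back to a small $\qq$-factorialization of $X$. It is big over $Y$, so it has an ample model $X^c$ over $Y$ by \cite{BCHM}. Let $\Delta^c$ be the push-forward of $\Delta$.

The pair $(X^c,\Delta^c)$ is crepant to $(X,\Delta)$ and has coefficients in $I$. Its generic fiber is $X_k$, because $A$ is ample. The push-forward of $\bar A$ is an integral Weil divisor that is ample over $Y$. By Theorem~\ref{thm polarized}, the fibrations $(X^c,\Delta^c)\to Y$ form a bounded set. Their general fibers lie in an admissible class by Lemma~\ref{lemma admissible}. As $(X,\Delta)\to Y$ is a vertical modification of $(X^c,\Delta^c)\to Y$, Theorem~\ref{thm vertical} applies.
\end{proof}

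\begin{proof}[Proof of Theorem \ref{thm elliptic}]
By \cite[Theorem 1.5 and Remark 5.1]{Fil24}, the divisor $K_X+\Delta$ is semi-ample. A multisection of degree $d$ gives an ample divisor of degree $d$ on the generic fiber, which is a curve. So the statement follows from Theorem~\ref{thm main}(1).
\end{proof}

\begin{remark}
For hyperstandard coefficients, Theorem~\ref{thm elliptic} does not need Theorem~\ref{thm polarized}. One can apply Theorem~\ref{thm vertical} directly to the families of good minimal models constructed in the proofs of \cite[Theorems 6.1 and 7.2]{Fil24}.
\end{remark}

\end{document}
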